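# Arithmetic criteria for the dimension of spectral measures at critical energies of quasiperiodic Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact arithmetic criterion for full spectral dimension, at almost every phase, on the critical energies of acceleration one of any analytic one-frequency Schrödinger operator. This includes the critical almost Mathieu operator and answers, in this class, a question of Jitomirskaya and Zhang. For arbitrary acceleration we locate the threshold at $\log q_{n+1}\approx a_1+\dots+a_n$. We also show that for almost every frequency the critical part of the density of states has packing dimension zero.

## 1. Introduction

Analytic one-frequency Schrödinger operators have two sources of singular continuous spectrum: resonances, when the Lyapunov exponent is positive, and criticality, when it vanishes. In the first case the size of the spectral measures reflects a competition between the Lyapunov exponent and $\beta(\alpha)=\limsup q_n^{-1}\log q_{n+1}$ [JZ, JLT]. This paper identifies the arithmetic that governs the second case.

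Let $V$ be real analytic on $\mathbb T$, and let $\alpha=[0;a_1,a_2,\dots]$ be irrational, with convergents $p_n/q_n$. Put $S_n=a_1+\dots+a_n$. Consider
$$(H_\theta u)(j)=u(j+1)+u(j-1)+V(\theta+j\alpha)u(j),\qquad A(z,E)=\begin{pmatrix}E-V(z)&-1\\1&0\end{pmatrix}.$$
Let $A_j(z,E)$ be the iterates of $A$ over $z\mapsto z+\alpha$. Let $L(E,y)$ be their Lyapunov exponent on the line $\operatorname{Im}z=y$, and $L(E)=L(E,0)$. Write $\Sigma$ for the spectrum and $\Sigma_0=\{L=0\}$.

An energy is *critical with acceleration* $\kappa\ge1$ if $L(E,y)=2\pi\kappa|y|$ for small $y$ [A]. The critical energies form the set $\Sigma_{cr}$, and those with $\kappa=1$ form $\Sigma^1_{cr}$. For the critical almost Mathieu operator, $V=2\cos2\pi\theta$, we have $\Sigma^1_{cr}=\Sigma$.

Let $\mu_\theta$ be the sum of the spectral measures of $\delta_0,\delta_1$, and $M_\theta$ its Borel transform. Let $dN=\frac12\int\mu_\theta\,d\theta$ be the density of states, and $\nu(E,r)=N(E+r)-N(E-r)$. The *spectral dimension* $s(\mu_\theta,S)$ on a set $S$ is the supremum of the $\gamma\in(0,1)$ such that
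$$\liminf_{t\downarrow0}t^{1-\gamma}|M_\theta(E+it)|<\infty\tag{1.1}$$
for $\mu_\theta$-a.e. $E\in S$. It is a lower bound for the packing dimension.

Jitomirskaya and Zhang [JZ] proved that on the supercritical energies $s=1$ exactly when $\beta(\alpha)=\infty$. They also proved that $\beta(\alpha)>0$ gives $s=1$ on $\Sigma_0$, and asked for an arithmetic criterion on $\Sigma_{cr}$. Define
$$v_n(\eta)=\operatorname{vol}\Big\{(u,u')\in[0,1]^{2n}:\ \sum_{k\le n}a_ku_ku'_k\le\eta\log q_{n+1}\Big\}.$$

**Theorem 1.** *Suppose $dN(\Sigma^1_{cr})>0$. If*
$$\sum_nv_n(\eta)=\infty\quad\text{for every }\eta>0,\tag{1.2}$$
*then $s(\mu_\theta,\Sigma^1_{cr})=1$ for a.e. $\theta$. If (1.2) fails, then $s(\mu_\theta,\Sigma^1_{cr})<1$ for a.e. $\theta$.*

For any acceleration we obtain two conditions that nearly match.

**Theorem 2.** *(i) If $\liminf S_n/\log q_{n+1}=0$, then $s(\mu_\theta,\Sigma_0)=1$ for every $\theta$.*

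*(ii) Suppose $dN(\Sigma_{cr})>0$ and $s(\mu_\theta,\Sigma_{cr})=1$ for a set of $\theta$ of positive measure. Then for every $\eta>0$ there are infinitely many $n$ with $q_n\le q_{n+1}^\eta$ and $S_n\le(\log q_{n+1})^{1+\eta}$.*

Typical frequencies lie at the opposite extreme.

**Theorem 3.** *(i) For a.e. $\alpha$, every analytic $V$ and $dN$-a.e. $E\in\Sigma_{cr}$,*
$$0<\limsup_{r\downarrow0}\frac{\log\log(1/r)}{\log(1/r)}\,\log\frac1{\nu(E,r)}<\infty .$$
*In particular, the restrictions to $\Sigma_{cr}$ of $dN$, and of $\mu_\theta$ for a.e. $\theta$, have packing dimension zero.*

*(ii) If $\sup S_n/n=\infty$, these restrictions have Hausdorff dimension zero. If $\sup S_n/n<\infty$, the lower local dimension of $dN$ is positive at every point of $\Sigma_0$.*

Earlier work at criticality mostly concerns the almost Mathieu spectrum as a set. Its Hausdorff dimension is at most $1/2$ [BJK1], is zero if $\beta(\alpha)>0$ [ALSZ], and is positive for a.e. $\alpha$ [QW]. The averages $S_n/n$ appear in the lower bounds of [HLQZ]. Its packing dimension is less than one unless $\alpha$ is Liouville [BJK2]. Even for this model, full dimension was undecided for Liouville frequencies with $\beta(\alpha)=0$.

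The picture behind our results is the semiclassical one of Wilkinson [W] and Helffer–Sjöstrand [HS]. A large partial quotient $a_k$ shrinks a band by a factor $e^{-a_kX}$, where $X$ measures the distance of the renormalized energy from a separatrix. We establish this with no assumption on the other partial quotients. We then show that the successive values of $X$ behave like independent copies of $uu'$. The logarithmic density of $uu'$ is the van Hove singularity of the square lattice.

We do not obtain an exact criterion for $\kappa\ge2$, and our singularity statements are proved only for almost every phase.

### 1.1. Blocks of energies

We use two results of Avila [A].

- **(G1)** $L(E,y)$ is continuous. In $y$ it is convex and piecewise linear, with slopes in $2\pi\mathbb Z$, and it is even for real $E$.
- **(G2)** If $L(E,\cdot)$ is positive and affine near $y$, the cocycle is uniformly hyperbolic on that line. Nearby, the slope is then constant and $L$ is harmonic in $E$. For $y=0$ and real $E$, uniform hyperbolicity means $E\notin\Sigma$.

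A *block* is a compact set $\mathcal K\subset\Sigma_0$, together with $y_0>0$ and $\Lambda\ge1$ such that $L(E,y_0)<\Lambda y_0$ on $\mathcal K$. The set $\Sigma_0$ is itself a block.

A block is *critical* if $L(E,y)=2\pi\kappa|y|$ for $E\in\mathcal K$, $|y|\le y_0$, and $\Lambda=2\pi\kappa+1$. The set $\Sigma_{cr}$ is a countable union of critical blocks.

A critical block with $\kappa=1$ is a *Harper block* if $\mathcal K=\Sigma\cap N^{-1}(J)$ for a closed dyadic interval $J$, and
$$L(E,y)=\max\{L(E),2\pi|y|\},\qquad|y|\le y_0,\tag{1.3}$$
for all $E$ in a real neighborhood of $\mathcal K$.

Up to a $dN$-null set, $\Sigma^1_{cr}$ is a countable union of Harper blocks. Indeed, let $E_0$ be a non-isolated point of a critical block with $\kappa=1$. By (G2), near $(E_0,y_0/2)$ the function $L(E,y)-2\pi y$ is analytic and depends only on $E$. It vanishes on the block, hence for all real $E$ near $E_0$. For these $E$, (G1) gives (1.3) for $|y|\le y_0/2$, and (G2) gives $L(E)=0$ when $E\in\Sigma$.

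Below, $c$ and $C$ denote positive constants that may depend on $V$, $\alpha$ and the block.

### 1.2. Spectral continuity, singularity and proof of Theorem 1

The basic object is the energy scale at which the density of states has mass $1/q_n$.

**Theorem 4.** *For every block there are a constant $Z_0$ and functions $m_n$ on $\mathcal K$ such that, for large $n$ and with $r_n=e^{-m_n}$:*

*(a) $0\le m_{n+1}-m_n\le Ca_{n+1}$ and $\log q_n-C\le m_n\le CS_n$;*

*(b) $\|A_j(x,E)\|\le Ce^{m_n(E)}$ for $x\in\mathbb T$, $|j|\le q_n$;*

*(c) $c/q_n\le\nu(E,Z_0r_n(E))\le C/q_n$.*

**Theorem 5.** *Let $\mathcal K$ be a block and $\theta\in\mathbb T$. For $\mu_\theta$-a.e. $E\in\mathcal K$ with $\liminf m_n(E)/\log q_{n+1}=0$, (1.1) holds for all $\gamma<1$.*

**Theorem 6.** *Let $\mathcal K$ be a critical block. For $dN$-a.e. $E\in\mathcal K$ with $\liminf m_n(E)/\log q_{n+1}>0$, the upper local dimension of $dN$ at $E$ is less than one.*

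Let $F(s)=s\log(e/s)$, $0\le s\le1$, be the distribution function of $uu'$.

**Theorem 7.** *Let $E$ be distributed according to normalized $dN$ on a Harper block. On an extended probability space there are two sequences $(W_k^-)$ and $(W_k^+)$, each i.i.d. with distribution $F$, such that almost surely, for large $n$,*
$$c\sum_{k\le n}a_kW_k^-\le m_n(E)\le C\sum_{k\le n}a_kW_k^+ .$$

We pass from $dN$ to $\mu_\theta$ by standard facts [F]. A $dN$-null set is $\mu_\theta$-null for a.e. $\theta$. If the upper (lower) local dimension of $dN$ is at most $d$ on a set $G$, then $G$ has packing (Hausdorff) dimension at most $d$. In the first case $s(\mu_\theta,G)\le d$ whenever $\mu_\theta(G)>0$. Finally, by ergodicity, $dN(G)>0$ implies $\mu_\theta(G)>0$ for a.e. $\theta$.

**Proof of Theorem 1.** Apply Theorem 7 and Lemma A.2 on each Harper block. If (1.2) holds, then $\liminf m_n/\log q_{n+1}=0$ for $dN$-a.e. $E$, and Theorem 5 applies. Otherwise the $\liminf$ is positive for $dN$-a.e. $E$, and Theorem 6 applies. ∎

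Theorem 2(i) follows at once from Theorems 4(a) and 5.

### 1.3. Corollaries for the almost Mathieu operator

**Corollary 1.** *Let $V=2\cos2\pi\theta$.*

1. *The spectral dimension of $\mu_\theta$ is one for a.e. $\theta$ if and only if (1.2) holds.*
2. *For a.e. $\alpha$, the density of states has Hausdorff and packing dimension zero.*
3. *The density of states has positive Hausdorff dimension if and only if $\sup S_n/n<\infty$.*

Qu and Wang [QW, Remark 1.2(ii)] expected the Hausdorff dimension in part 2 to be a positive constant. Part 2 disproves this. Together with their theorem, it shows that the dimension of the spectrum is typically carried by a $dN$-null set.

The series in (1.2) is needed. Take $a_{n+1}=\lceil e^{t_na_n}\rceil$ with $t_n=1/(n\log^\sigma n)$, $\sigma>0$, starting from a large value. Then $\log q_{n+1}\sim t_na_n$ and $S_{n-1}=o(t_na_n)$, so $v_n(\eta)\asymp t_n\log(1/t_n)$. All these frequencies are Liouville, with $\beta(\alpha)=0$ and $S_n/\log q_{n+1}\to\infty$. The dimension is full exactly when $\sigma\le2$.

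The rest of the paper is arranged as follows. Sections 2, 3 and 4 prove Theorems 4, 5 and 6. Section 5 proves Theorems 7, 2(ii) and 3. Two elementary lemmas are left to the Appendix.

### 1.4. Preliminaries

Every orbit of the rotation meets any interval of length $2/q_n$ within $q_n$ steps.

By the Thouless formula, $L$ is the logarithmic potential of $dN$. For real $E$, its mean over the circle $|z-E|=t$ is therefore $L(E)+J(E,t)$, where
$$J(E,t)=\int_0^t\nu(E,s)\,\frac{ds}s.$$

For $\operatorname{Im}E>0$ there is an analytic function $\mathfrak m$, defined near $\mathbb T$ with values in the upper half-plane, such that $\mathfrak m(z+\alpha)=E-V(z)-1/\mathfrak m(z)$. For small $y$ we have $L(E,y)=\operatorname{Re}\int\log\mathfrak m(x+iy)\,dx$, which does not depend on $y$. With (G1), this gives
$$L(E,y)\ge L(E)\quad\text{for all }E\in\mathbb C.\tag{1.4}$$

Let $\lambda(t)$ be the logarithm of the spectral radius of an $SL(2,\mathbb C)$ matrix with trace $t$. It is $\frac12$-Hölder, and $\lambda(t)\ge c\operatorname{dist}(t,[-2,2])$ on bounded sets.

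We use the following classical results.

- **Cartan estimates.**
  - If $u$ is subharmonic and $u\le u(0)+b$ on $|z|<8\rho$, then $u\ge u(0)-Cb$ on some segment $[-\rho,\rho]+iy$ with $|y|\le\rho$.
  - If $p\ge0$ is superharmonic on $|z|<4\rho$, its means over that disc and over $[-\rho,\rho]$ are at most $Cp(0)$.
  - Let $f$ be holomorphic with $|f|\le C$ on a disc, and $|f|\ge c$ somewhere on a smaller concentric disc. Then on the smaller disc $\{|f|\le s\}$ is covered by boundedly many discs of radius $C's^{c'}$.
- **Avalanche principle** (see [GS]; this form is the local-to-global lemma of [GH, Ch. 5] in $\mathbb H^3$). There is an absolute $C$ with the following property. If $T_i\in SL(2,\mathbb C)$, $t>0$ and $\log\|T_{i+1}T_i\|\ge\max(\log\|T_i\|,\log\|T_{i+1}\|)+t+C$ for all $i$, then $\log\|T_n\cdots T_1\|\ge tn$.
- **Wiener–Masani factorization** [WM]. A smooth positive definite matrix function on a circle equals $\Xi^*\Xi$, where $\Xi$ is holomorphic in the disc, and continuous and invertible on its closure. The factor is unique if it is positive definite at the center.

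## 2. A priori bounds

### 2.1. Adapted metrics

Fix a block and $E\in\mathcal K$. By convexity $L(E,y)\le\Lambda|y|$. Let $\xi_j(z)$ be the first row of $A_j(z,E)$, and $f_{jk}=\det(\xi_j,\xi_k)$. Up to sign, $f_{jk}$ is an entry of $A_{k-j}(z+j\alpha)$, and $|f_{j,j+1}|=1$. For $y=\operatorname{Im}z$ and $\delta>\Lambda|y|$, define
$$h_\delta(z)=\sum_{j\in\mathbb Z}e^{-2\delta|j|}\xi_j^*\xi_j,\qquad D_\delta(z)^2=\det h_\delta(z)=\sum_{j<k}e^{-2\delta(|j|+|k|)}|f_{jk}(z)|^2 .\tag{2.1}$$
These are Lyapunov norms, and $D_\delta$ is a weighted form of the quantity used in power-law subordinacy [JL]. The series converge by unique ergodicity, and $\log D_\delta$ is subharmonic.

The form
$$h^{(k)}_\delta(z):=A_k^*h_\delta(z+k\alpha)A_k=\sum_je^{-2\delta|j-k|}\xi_j^*\xi_j$$
lies between $e^{\mp2\delta|k|}h_\delta(z)$. Write $\|\cdot\|_\delta$ for operator norms taken with respect to the unimodular forms $\hat h=h_\delta/D_\delta$ at the source and the target. Then
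$$\|A_k(z)\|_\delta\le e^{\delta|k|},\qquad|\log D_\delta(z+k\alpha)-\log D_\delta(z)|\le2\delta|k|.\tag{2.2}$$
Put
$$m(\delta)=\max_{\mathbb T}\log D_\delta,\qquad g(\delta)=\int_{\mathbb T}\log D_\delta-\log\coth\delta .$$

**Lemma 2.1.** *(i) There is $\delta_0>0$ such that $D_{\delta+\Lambda|y|}(z)\le e^{m(\delta)}$ for $\delta\le\delta_0$, $|y|\le y_0$.*

*(ii) Suppose $\delta\le1$ and $D_\delta\le D$ on a horizontal line. Then on this line, for $E'\in\mathbb C$ and $j\ge0$,*
$$\log\|A_j(z,E')\|_\delta\le\delta j+C_0(1+\delta j)|E'-E|D,$$
*where $C_0$ is absolute and the norms are those defined at $E$.*

*(iii) The function $g$ is nonincreasing.*

*Proof.* (i) By symmetry take $y\ge0$. Each term $e^{-2(\delta+\Lambda y)(|j|+|k|)}|f_{jk}|^2$ is periodic and is the squared modulus of a holomorphic function. On $y=y_0$ the sum is bounded by a constant, since $L(E,y_0)<\Lambda y_0$. On $y=0$ it is at most $e^{2m(\delta)}$, and $e^{2m(\delta)}\ge c/\delta$ exceeds that constant for small $\delta$. Apply the maximum principle to finite partial sums.

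(ii) We have $A(z,E')=A(z,E)(I-(E'-E)e_2e_1^T)$. The norm of $e_2e_1^T$ in $\hat h(z)$ is $w(z)=\xi_0\hat h^{-1}\xi_0^*$. By (2.2), $w(z+j\alpha)\le e^{2\delta|j|}\xi_j\hat h(z)^{-1}\xi_j^*$. Moreover
$$\sum_je^{-2\delta|j|}\xi_j\hat h^{-1}\xi_j^*=\operatorname{tr}(\hat h^{-1}h_\delta)=2D_\delta.$$
Hence $\sum_{|j|\le1/\delta}w(z+j\alpha)\le2e^4D$, and the claim follows by multiplying the one-step bounds.

(iii) For $\delta'<\delta$ one has $e^{-2\delta'|j|}=\sum_kb_ke^{-2\delta|j-k|}$, where
$$b_0=\frac{\cosh2\delta-e^{-2\delta'}}{\sinh2\delta},\qquad b_k=e^{-2\delta'|k|}\,\frac{\cosh2\delta-\cosh2\delta'}{\sinh2\delta}\quad(k\ne0).$$
These numbers are positive, with sum $\coth\delta'/\coth\delta$. Normalize them to probabilities $\pi_k$. Put $\bar h=\sum\pi_kh_\delta^{(k)}$ and $U_k=\bar h^{-1/2}h_\delta^{(k)}\bar h^{-1/2}$. Since $\sum\pi_kU_k=I$,
$$2(g(\delta')-g(\delta))=\int_{\mathbb T}\sum_k\pi_k(\operatorname{tr}U_k-2-\log\det U_k)\ge0.\tag{2.3}$$ ∎

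### 2.2. The key estimate

The next lemma says that, at a maximum point, the sum (2.1) is carried by $|j|+|k|\lesssim q_n$. Passing to a good horizontal line is an idea from [AJS].

**Lemma 2.2.** *There is an integer $K$ with the following property. Let $q=q_n$ be large, let $K/q\le\delta\le\delta_0$, and let $\theta$ maximize $D_\delta$ on $\mathbb T$. Then*
$$\log D_{\delta'}(\theta)\ge m(\delta)-Cq(\delta'-\delta)\quad(\delta'\ge\delta),\qquad\int_{\mathbb T}\log D_\delta\ge m(\delta)-C\delta q.\tag{2.4}$$

*Proof.* Write $m=m(\delta)$ and let $l=2^iKq$, $i\ge1$. Let $G_+(z)$ be the part of the sum in (2.1) with $|j|,|k|<2l$ and $k\ge l$. Define $G_-$ in the same way with $j\le-l$. We claim that
$$G_\pm(\theta)\le e^{2m-l/q}.\tag{2.5}$$
In the proof of this claim, constants do not depend on $K$.

Suppose (2.5) fails for $G_+$. By Lemma 2.1(i), $G_+\le e^{2m+Cl/q}$ on $|z-\theta|<8/q$. By Cartan's estimate, $G_+\ge e^{2m-Cl/q}$ on a horizontal segment of length $2/q$ at some height $|y|\le1/q$.

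Use $h=h_{\delta_1}$ and $D=D_{\delta_1}$ with $\delta_1=\delta+\Lambda/q$, so that $D\le e^m$ on this line. We have $\sum_je^{-2\delta_1|j|}|f_{jk}|^2=D^2\xi_kh^{-1}\xi_k^*$. Therefore, on the segment,
$$e^{2m-Cl/q}\le D^2\sum_{k\ge l}e^{-2\delta_1k}\xi_kh^{-1}\xi_k^*\le e^{-2\delta_1l}D^2\operatorname{tr}(h^{-1}h^{(l)})\le2e^{2m-2\delta_1l}\|A_l\|_{\delta_1}^2 .$$
If (2.5) fails for $G_-$, the same holds for $A_{-l}$, and hence for $A_l$ on a translated segment.

Every orbit meets the segment within $q$ steps. So by (2.2), on the entire line,
$$\log\|A_l\|_{\delta_1}\ge\delta_1l-Cl/q-2\delta_1q\ge0.99\,\delta_1l,$$
provided $K$ is large. Also $\log\|A_{l/2}\|_{\delta_1}\le\delta_1l/2$ and $\delta_1l\ge K^2$. The avalanche principle, applied to products of length $l/2$, gives $L(E,y)\ge\delta_1/2>\Lambda/q$. This contradiction proves (2.5).

View the terms of $D_\delta(\theta)^2e^{-2m}$ as a probability distribution on pairs $(j,k)$. By (2.5), the mean of $|j|+|k|$ is at most $Cq$. Jensen's inequality gives the first bound in (2.4).

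For the second bound, note that $m-\log D_{\delta+4\Lambda/q}$ is nonnegative and superharmonic on $|z-\theta|<4/q$, and is at most $C$ at $\theta$. So the mean of $m-\log D_\delta$ over $[\theta-1/q,\theta+1/q]$ is at most $C$. Cover $\mathbb T$ by $q$ translates of this interval and use (2.2). ∎

### 2.3. Proof of Theorem 4

Set $m_n=m(K/q_n)$ and $g_n=g(K/q_n)$. By Lemma 2.1(iii) and (2.4),
$$g_n\text{ is nondecreasing},\qquad m_n=\log q_n+g_n+O(1).\tag{2.6}$$
By (2.4) with $q=q_{n+1}$, we have $m_{n+1}-m_n\le Cq_{n+1}/q_n$. This proves (a). Part (b) holds because the entries of $A_j$ are among the $\pm f_{ik}$ with $|i|+|k|\le|j|+2$.

Write $q=q_n$. Lemma 2.1(ii) gives
$$L(E')\le(1+C_0Z)K/q\qquad\text{for }|E'-E|\le Zr_n.\tag{2.7}$$
Using $L\ge0$ and the formula for circle means, we get, for real $E'$ with $|E'-E|\le Zr_n$ and for $s\le\frac12$,
$$\nu(E,Zr_n)\le\frac{C_Z}q,\qquad\nu(E',sr_n)\le\frac{C_Z}{q\log(1/s)}.\tag{2.8}$$

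The lower bound in (c) uses Kotani's identity [K]. Take $\mathfrak m$ at the energy $E+it$, and put $\chi=\log(1+t|\mathfrak m|^2/\operatorname{Im}\mathfrak m)$. Then $\int\chi=2L(E+it)$.

Consider the real unimodular forms $P_x(v)=|v_1-\mathfrak m(x)v_2|^2/\operatorname{Im}\mathfrak m(x)$. The matrix $A(x,E)$ sends $\mathfrak m(x)$ to $\mathfrak m(x+\alpha)-it$, which is at hyperbolic distance $\chi(x)$ from $\mathfrak m(x+\alpha)$. So its squared norm from $P_x$ to $P_{x+\alpha}$ is $e^{\chi(x)}$. Also $\xi_0P_x^{-1}\xi_0^*=(e^{\chi(x)}-1)/t$. With $\chi_j=\chi(x+j\alpha)$, it follows that
$$2D_\delta(x)\le\operatorname{tr}(P_x^{-1}h_\delta)\le\frac1t\sum_je^{-2\delta|j|}\chi_j\exp\Big(2\sum_{|i|\le|j|}\chi_i\Big).$$

Suppose $L(E+it)\le c_0\delta$, with $c_0$ a small absolute constant. By the maximal ergodic inequality, on a set of $x$ of measure at least $\frac34$ we have $\sum_{|i|\le j}\chi_i\le\delta(j+1)/2$ for all $j\ge0$. On this set $D_\delta\le C/t$. But by (2.4), $\log D_\delta\ge m(\delta)-C\delta q$ on at least half of $\mathbb T$.

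Taking $\delta=K'/q$ with $K'\ge K$, we conclude that $L(E+it)\ge c_0K'/q$ for some $t\le C_{K'}r_n$. Since $L$ is nonnegative and subharmonic, $J(E,2t)\ge c_0K'/(3q)$. On the other hand, $J(E,r_n)\le(1+C_0)K/q$ by (2.7).

Fixing $K'$ large, we obtain $J(E,Z_0r_n)-J(E,r_n)\ge1/q$ for a constant $Z_0$. Hence $\nu(E,Z_0r_n)\ge c/q$. ∎

By the Thouless formula, (c) also gives
$$q_nL(E+iZr_n)\ge c\log(1+Z^2/Z_0^2).\tag{2.9}$$

## 3. Spectral continuity

**Proof of Theorem 5.** As in [JZ], we compare with a periodic operator. Fix $\gamma\in(0,1)$ and $\eta=(1-\gamma)/27$. Write $q=q_n$, $Q=q_{n+1}$, and
$$\mathcal W_n=\{E\in\mathcal K:m_n(E)\le\eta\log Q\}.$$
If $\mathcal W_n$ is nonempty, then $q\le CQ^\eta$.

Tildes refer to the operator with potential $V(\theta+jp_n/q_n)$, and $\tilde\tau$ is its discriminant. The two potentials differ by at most $C|j|/Q$. Commuting the position operator with the resolvent shows that $\|j\,(\tilde H-z)^{-1}\delta_i\|\le C(\operatorname{Im}z)^{-2}$ for $i=0,1$ and $\operatorname{Im}z\le1$. By the resolvent identity,
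$$|M_\theta(z)-\tilde M(z)|\le C\qquad\text{for }Q^{-1/3}\le\operatorname{Im}z\le1.\tag{3.1}$$

Let $E\in\mathcal W_n$ and $|z-E|\le Q^{-3\eta}$. By Theorem 4(b) and telescoping, the periodic monodromy matrices at $z$ are $O(Q^\eta)$. Hence $|\tilde\tau'|\le CQ^{4\eta}$ on half of this disc, and
$$|\tilde M(z)|\le CQ^\eta|\tilde\tau(z)^2-4|^{-1/2}.\tag{3.2}$$

Let $d=Q^{-8\eta}$. We have $\tilde\mu\le2q\,d\tilde N$ and $q\tilde L=\lambda(\tilde\tau)$. So the Thouless formula gives
$$d\operatorname{Im}\tilde M(E+id)\le Cq\big(\tilde L(E+2id)-\tilde L(E+id)\big)\le C(Q^{4\eta}d)^{1/2}.$$
By (3.1), $\mu_\theta([E-2d,E+2d])\le CQ^{-2\eta}$. The points of $\mathcal W_n$ within $d$ of one of the $2q$ zeros of $\tilde\tau^2-4$ therefore have $\mu_\theta$-measure at most $CQ^{-\eta}$. This is summable in $n$.

Let $E$ be any other point of $\mathcal W_n$. All zeros of $\tilde\tau^2-4$ are real, and $\tilde L(E+it)\ge ct$ for small $t$. Hence
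$$|\tilde\tau^2-4|(E+iQ^{-1/3})\ge|\tilde\tau^2-4|(E)\ge c\,|\tilde\tau^2-4|(E+id/q)\ge c\sinh^2\big(q\tilde L(E+id/q)\big)\ge cd^2 .$$
By (3.1) and (3.2), $|M_\theta(E+it)|\le CQ^{9\eta}=Ct^{\gamma-1}$ for $t=Q^{-1/3}$.

The energies in the theorem lie in infinitely many $\mathcal W_n$, so the Borel–Cantelli lemma finishes the proof. ∎

## 4. Spectral singularity

### 4.1. Growth of the scales and proof of Theorem 6

Let $\mathcal K$ be a critical block. The map $N$ sends $dN$ to Lebesgue measure $\mathbb P$ on $[0,1]$. For a Harper block we use normalized Lebesgue measure on $J$ instead.

Let $\mathcal F_k$ be the partition into dyadic intervals of length in $[C_1/q_k,2C_1/q_k)$, where $C_1$ is chosen in Section 4.5. Put
$$X_k(E)=\frac{m_k(E)-m_{k-1}(E)}{a_k}\in[0,C].$$
On an atom $I$ of $\mathcal F_k$, let $X_k^-$ and $X_k^+$ be the infimum and supremum of $X_k$ over $\mathcal K\cap N^{-1}(I)$. If that set is empty, let both equal $1$.

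**Proposition 1.** *There are $\varepsilon_k=C(a_k^{-c}+e^{-c\sqrt{q_{k-1}}})$ such that for $\varepsilon_k\le s\le c$,*
$$\mathbb P(X_k^-\le s\mid\mathcal F_{k-1})\le C/\log(1/s).\tag{4.1}$$
*For a Harper block, moreover,*
$$\mathbb P(X_k^-\le s\mid\mathcal F_{k-1})\le CF(s),\qquad\mathbb P(X_k^+\le s\mid\mathcal F_{k-1})\ge cF(s).\tag{4.2}$$

**Proposition 2.** *For every $a_*$ there are $l$ and $c>0$ such that on $\mathcal K$*
$$g_n\ge c\,\#\{k\le n:\ a_{k+1},\dots,a_{k+l}<a_*\}-C.$$

Fix $\eta>0$. By (4.1), the event $\mathcal B_k=\{X_k^-\le a_k^{-\eta}\}$ has conditional probability at most $C_\eta/\log(2a_k)+Cq_{k-1}^{-1/2}$. The second term is summable. So among the indices where it dominates, almost surely only finitely many $\mathcal B_k$ occur. We replace those events by the empty set, and may thus assume
$$\mathbb P(\mathcal B_k\mid\mathcal F_{k-1})\le C_\eta/\log(2a_k).\tag{4.3}$$

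**Proof of Theorem 6.** We first show that for a.e. $E\in\mathcal K$ and large $n$,
$$g_n\ge c\log q_n.\tag{4.4}$$
Take $\eta=\frac12$, $w_k=\log(2a_k)$ and $G_n=\sum_{k\le n}w_k\ge\log q_n$. If $a_k\ge a_*$, with $a_*$ large, and $\mathcal B_k$ does not occur, then $g_k-g_{k-1}\ge w_k$ by (2.6).

By (4.3), $\sum w_k^2\,\mathbb P(\mathcal B_k\mid\mathcal F_{k-1})/G_k^2\le C\sum w_k/G_k^2<\infty$. The martingale strong law therefore gives
$$g_n\ge\tfrac12\sum_{k\le n,\ a_k\ge a_*}w_k-o(G_n).$$
The set counted in Proposition 2 has at least $n-l-l\,\#\{k\le n:a_k\ge a_*\}$ elements. Combining the two bounds yields (4.4).

Next fix $\eta>0$. We claim that for a.e. $E$, all small dyadic $r$, and all $n$ with $Z_0r_n(E)\ge r$,
$$\nu(E,r)\ge\frac{r^{1+\eta}}{q_nr_n(E)}.\tag{4.5}$$
Fix $r$, $n$ and a dyadic $\rho\ge r/(2Z_0)$. By Theorem 4(c), the set $\{\rho\le r_n<2\rho\}$ is covered by $Cq_n$ intervals of length $C\rho$, hence by $Cq_n\rho/r$ intervals of length $r$. Those containing a point of this set that violates (4.5) have total mass at most $Cr^\eta$. There are $O(\log^2(1/r))$ pairs $(n,\rho)$, so Borel–Cantelli proves the claim.

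For $Z_0r_{n+1}\le r<Z_0r_n$ we also have $\nu(E,r)\ge c/q_{n+1}$. Together with (4.5) and (2.6), this bounds the upper local dimension by
$$\limsup_n\frac{\log q_{n+1}}{\log q_{n+1}+g_n}.$$
By (4.4), $g_n\ge cm_n$ for large $n$. The theorem follows. ∎

### 4.2. The renormalized cocycle

We use commuting pairs as in [AK]; compare the monodromization of [BF]. Fix $E_0\in\mathcal K$ and a large $n$, and write
$$q=q_n,\quad a=a_{n+1},\quad\delta=K/q,\quad m=m_n(E_0),\quad r=e^{-m}.$$
Let $\theta$ maximize $D_\delta$. Put $\varrho=\|q_{n-1}\alpha\|$ and $\omega=[0;a_{n+1},a_{n+2},\dots]$. Introduce coordinates
$$z=\theta\pm\varrho x,\qquad E=E_0+r\zeta.$$
The sign is chosen so that translation by $q_n\alpha$ is $x\mapsto x+\omega$, and translation by $q_{n-1}\alpha$ is $x\mapsto x-1$. Let $\max(10,K)\le R\le\sqrt q$ and $\delta_1=\delta+4\Lambda R/q$.

**Lemma 4.1.** *On $|x|<4R$ there are a holomorphic $SL(2,\mathbb C)$-valued function $B$, real for real $x$, and a superharmonic $p\ge0$ with $p(0)\le CR$, such that*
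$$e^{m-p}B^*B\le h_{\delta_1}\le e^mB^*B,\qquad h_{\delta_1}\le h_{\delta+\Lambda|y|}\le e^{m+p}B^*B.$$

*Proof.* Put $p_1=m-\log D_{\delta_1}$. It is nonnegative by Lemma 2.1(i), and $p_1(0)\le CR$ by (2.4). Factor $h_{\delta_1}=\Xi^*\Xi$ on $|x|=4R$, with $\Xi(0)$ positive definite. By uniqueness, $\Xi$ is real for real $x$.

The maximum principle gives $h_{\delta_1}\le\Xi^*\Xi$ and $|\det\Xi|\le e^m$ in the disc. Both $\Xi^*\Xi$ and $h_{\delta+\Lambda|y|}$ dominate $h_{\delta_1}$ and have determinant at most $e^{2m}$. So both are at most $e^{2p_1}h_{\delta_1}$. Take $B=\Xi/\sqrt{\det\Xi}$ and $p=3p_1$. ∎

If translation by $j\alpha$, $j\ge0$, sends $x$ to $x'$, set $\mathcal A_j(x,\zeta)=B(x')A_j(z,E)B(x)^{-1}$. Lemmas 2.1(ii) and 4.1 give
$$\log\|\mathcal A_j(x,\zeta)\|\le\tfrac12(p(x)+p(x'))+(K+\Lambda|\operatorname{Im}x|)(1+C_0|\zeta|)\,j/q+C_0|\zeta|.\tag{4.6}$$
The left side is subharmonic in $x$, so we may average (4.6) over discs.

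Put $\mathcal A=\mathcal A_{q_n}$ and $\mathcal G=\mathcal A_{q_{n-1}}$. Averaging over discs of radius $R$ gives, for $|x|\le R$,
$$\|\mathcal A\|,\|\mathcal G\|\le e^{CR(1+|\zeta|)},\qquad\mathcal A(x-1)\mathcal G(x)=\mathcal G(x+\omega)\mathcal A(x).\tag{4.7}$$

The first return map to $[0,1+\omega)+iY$ is $x\mapsto x+\omega$ for $\operatorname{Re}x<1$, with matrix $\mathcal A$. Otherwise it is $x\mapsto x-1$, with matrix $\mathcal G$. The mean return time is $1/((1+\omega)\varrho)$.

### 4.3. Bounded partial quotients: proof of Proposition 2

Fix $R=\max(10,K)$ and $\zeta=0$. The intervals $[\delta_1/2,\delta_1]$ for different $n$ have bounded overlap, and $\delta_1/2\ge\delta$. It therefore suffices to show that $g(\delta_1/2)-g(\delta_1)\ge c$ when $n$ is large and $a_{n+1},\dots,a_{n+l}<a_*$.

Suppose not. Then there is a sequence of examples with $n,l\to\infty$ and $g(\delta_1/2)-g(\delta_1)\to0$. Pass to a subsequence along which $\mathcal A$, $\mathcal G$ and $\omega$ converge. The limit of $\omega$ is irrational. We may also assume convergence of the holomorphic functions
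$$\mathcal Q=e^{-m}B^{-T}\Big(\sum_je^{-2\delta_1|j|}\xi_j^T\xi_j\Big)B^{-1},$$
since $\|\mathcal Q\|\le1$ by Lemma 4.1. They satisfy $\det\mathcal Q(0)\ge c$.

*The limit preserves $\mathcal Q$.* In (2.3) we have $\pi_k\ge c/q$ for $|k|\le3q$, and $U_k$ changes by a factor at most $e^{2\delta_1}$ per step. Hence $\max_{|k|\le2q}\|U_k-I\|\to0$ in measure on $\mathbb T$.

If this maximum is small at $z$, then $h_{\delta_1}^{(k)}$ is relatively close to $h_{\delta_1}$ at $z+j\alpha$, for all $0\le j<q$ and $|k|\le q$. The $q$ translates by $-j\alpha$ of the interval $|x|\le3$ have bounded overlap. So this closeness also holds on all but a vanishing proportion of that interval.

In the limit, therefore,
$$\mathcal A^T\mathcal Q(x+\omega)\mathcal A=\mathcal Q(x)=\mathcal G^T\mathcal Q(x-1)\mathcal G.$$
Thus $\det\mathcal Q$ is a positive constant. Conjugation by $\mathcal Q^{1/2}$ turns $\mathcal A$ and $\mathcal G$ into rotations by real analytic angles $\phi$ and $\psi$.

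*The limit has zero exponent off the real line.* The Schrödinger cocycle is homotopic to a constant. So the relation in (4.7) holds for lifts to the universal cover of $SL(2,\mathbb R)$, and this persists in the limit. Hence
$$\phi(x-1)+\psi(x)=\psi(x+\omega)+\phi(x).$$
For small $Y$, the Lyapunov exponent of the limiting return cocycle is a multiple of
$$\Big|\operatorname{Im}\Big(\int_0^1\phi(x+iY)\,dx+\int_1^{1+\omega}\psi(x+iY)\,dx\Big)\Big|.$$
The inner bracket is real at $Y=0$, and its derivative in $Y$ vanishes by the previous identity. So the exponent is zero.

Before the limit, criticality makes this exponent equal to $2\pi\kappa|Y|/(1+\omega)$. But the exponent is an infimum of integrals that pass to the limit by dominated convergence, so it is upper semicontinuous. This is a contradiction. ∎

### 4.4. A large partial quotient

Fix a large $Z$. Constants may now depend on $Z$ unless stated otherwise. Let $a$ and $n$ be large, and take $R=\min\{c\log a,\sqrt q\}$. Choose $c$ so small that $\mathcal A$, $\mathcal G$ and their $x$-derivatives are bounded by $a^{1/100}$ for $|x|\le R-1$, $|\zeta|\le4Z$. Write
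$$u(\zeta,Y)=qL(E_0+r\zeta,\pm\varrho Y).$$

The next lemma replaces Chambers' formula.

**Lemma 4.2.** *There are $c_2>0$, $\varepsilon=e^{-cR}$ and a trigonometric polynomial $T(x,\zeta)=\sum_{|l|\le\kappa}t_l(\zeta)e^{2\pi ilx}$ such that the following hold for $|\zeta|\le2Z$ and $|Y|\le c_2R$.*

*(i) The $t_l$ are holomorphic, $t_{-l}(\zeta)=\overline{t_l(\bar\zeta)}$, and $|t_l|\le e^{C(1+|\zeta|)}$ with $C$ independent of $Z$.*

*(ii) We have $u(\zeta,Y)\le\int_0^1\lambda(T(x+iY,\zeta))\,dx+\varepsilon$. If the integrand is everywhere at least $\varepsilon$, then $u$ equals the integral up to an error $\varepsilon$.*

*(iii) If $E=E_0+r\zeta\in\mathcal K$, then $|m_n(E)-m|\le C$. If in addition $\lambda(T(\cdot,\zeta))\ge s$ on a real interval of length $b\le1$, with $bs\ge\varepsilon$, then $X_{n+1}(E)\ge cbs$.*

*Proof.* (i) Let $\tau=\operatorname{tr}\mathcal A$ and $k=\lfloor\sqrt a\rfloor$. If $\lambda(\tau(x))\ge1$, Lemma A.1(ii) gives $\log\|\mathcal A_{kq}(x)\|\ge k\lambda(\tau(x))-o(k)$. Compare this with (4.6) averaged over a unit disc, where $p$ contributes $O(R^3)=o(k)$. We obtain
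$$|\tau(x,\zeta)|\le\exp\big((C+\Lambda|\operatorname{Im}x|)(1+C_0|\zeta|)\big),\tag{4.8}$$
with $C$ independent of $Z$. By (4.7), $\tau(x+1)-\tau(x)=O(a^{-0.9})$.

Integrate $\tau(w)\cot\pi(w-x)$ around the rectangle $|\operatorname{Re}(w-x)|\le\frac12$, $|\operatorname{Im}w|\le R/2$. The vertical sides cancel up to $O(a^{-1/2})$. The horizontal sides may be moved to $[0,1]\pm iR/2$ with the same error. Expanding the cotangent gives
$$\tau(x,\zeta)=\sum_{l\in\mathbb Z}t_l(\zeta)e^{2\pi ilx}+O(a^{-1/2}),\qquad|\operatorname{Re}x|\le2,\ |\operatorname{Im}x|\le R/4.$$
Here $t_l$ is the integral of $\tau(w)e^{-2\pi ilw}$ over $[0,1]-i\operatorname{sgn}(l)R/2$, and $t_0$ is the average over the two sides. This and (4.8) on the real line give (i).

Let $T$ be the part of the series with $|l|\le\kappa$. For $|\zeta|$ below a small constant, $\Lambda(1+C_0|\zeta|)\le2\pi\kappa+2$. For these $\zeta$, (4.8) gives $|t_l|\le Ce^{(2\pi\kappa+2-2\pi|l|)R/2}$. Hence $|\tau-T|\le e^{-cR}$ when $|\operatorname{Im}x|\le cR$.

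For all $|\zeta|\le4Z$ we have $|\tau-T|\le Ce^{C|\operatorname{Im}x|}$. The three circles theorem in $\zeta$ now yields, for suitable $c_2$ and $\varepsilon=e^{-cR}\ge a^{-1/200}$,
$$|\tau-T|\le\varepsilon^3\qquad(|\operatorname{Re}x|\le2,\ |\operatorname{Im}x|\le c_2R,\ |\zeta|\le2Z).$$

(ii) A full cycle of the return map consists of $a+O(1)$ factors $\mathcal A$ and one factor $\mathcal G$. It takes $(a+O(1))q$ steps of the rotation. Lemma A.1(i) and comparison of the Riemann sum with the integral give the upper bound.

In the hyperbolic case, (4.7) shows that $\mathcal G(x)$ intertwines the spectral projections of $\mathcal A(x)$ and $\mathcal A(x-1)$ up to $O(a^{-0.9})$. So $\mathcal G$ maps the narrow cone of Lemma A.1(ii) back into the wide cone, changing norms by a factor at most $a^{1/100}$. That lemma then applies to every cycle and gives the lower bound.

(iii) Let $v$ and $v^0$ be solutions at $E$ and $E_0$, at a real phase, with the same initial data. By variation of constants,
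$$|v^0(j)-v(j)|\le|E-E_0|\sum|f_{ij}|\,|v(i)|,$$
where $i$ lies between $0$ and $j$, and $f_{ij}$ is taken at $E_0$. Cauchy–Schwarz and (2.1) give
$$h^{E_0}_{\delta_1}\le h^{E_0}_{3\delta}\le(1+|\zeta|)^2h^E_\delta .\tag{4.9}$$
With (2.4), this shows $m_n(E)\ge m-C$. The opposite inequality follows from Theorem 4(c) at $E$ and (2.8) at $E_0$.

Place the given interval in $[0,2]$ and let $k=\lfloor b/(2\omega)\rfloor$. Since $\int_0^2p\le CR^2$, there is $x$ in its left half with $p(x)+p(x+k\omega)\le CR^2/b$. Lemma A.1(ii) gives $\log\|\mathcal A_{kq}(x,\zeta)\|\ge cabs$.

Since $kq\le q_{n+1}$, (4.9) and Lemma 4.1 give
$$h^E_{K/q_{n+1}}(z)\ge c\big(h^E_\delta(z)+A_{kq}^*h^E_\delta(z+kq\alpha)A_{kq}\big)\ge ce^{m-CR^2/b}\,B^*\big(I+\mathcal A_{kq}^*\mathcal A_{kq}\big)B.$$
Taking determinants, $m_{n+1}(E)\ge m+cabs-CR^2/b$. The last term is negligible because $bs\ge a^{-1/200}$. ∎

### 4.5. Proof of Proposition 1

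Take $k=n+1$ and an atom $I$ of $\mathcal F_n$. By Theorem 4(c) and the Vitali lemma, $\mathcal K\cap N^{-1}(I)$ is covered by boundedly many intervals $|E-E_0|\le5Z_0r_n(E_0)$ with $E_0\in\mathcal K$. For the upper bounds we work in one such interval.

The sets constructed below are unions of boundedly many intervals. Rounding their $N$-images to atoms of $\mathcal F_{n+1}$ changes conditional probabilities by $O(1/a)$. This is harmless for $s\ge\varepsilon_k$.

**Any acceleration.** Define the holomorphic vector
$$\Omega(\zeta)=\big(t_\kappa t_{-\kappa}-1,\ (t_l)_{|l|<\kappa}\big).$$
Let $E\in\mathcal K$. Then $u(\zeta,Y)=2\pi\kappa q\varrho Y$ for $Y>0$, and $q\varrho=1-O(1/a)$. Lemma 4.2(ii) at $Y=c_2R$ therefore gives $|t_{\pm\kappa}(\zeta)|\ge1-\varepsilon^c$.

Averaging $T^2$ over the $2\kappa$ extremal points of its top harmonic gives
$$\max_xT^2\ge4|t_\kappa|^2+\sum_{|l|<\kappa}|t_l|^2\ge4+c|\Omega|^2-C\varepsilon^c .$$
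So if $|\Omega|$ exceeds a suitable small power of $\varepsilon$, then $\lambda(T)\ge c|\Omega|$ on an interval of length $c|\Omega|^2$. By Lemma 4.2(iii),
$$X_{n+1}(E)\ge c|\Omega(\zeta)|^3.$$

Next, $|\Omega(iZ_0)|\ge c$. Otherwise, at $\zeta=iZ_0$ and a suitable bounded height $Y$, the values of $T$ would lie close to $[-2,2]$. Lemma 4.2(ii) would make $u(iZ_0,Y)$ small, contradicting (1.4) and (2.9).

By Cartan's estimate, the set $\{X_{n+1}\le s\}$ is thus covered by boundedly many $\zeta$-intervals of length $Cs^c$. Now (2.8) gives (4.1).

**Harper blocks.** By (1.3) and (2.7), $u(\zeta,c_2R)=2\pi q\varrho c_2R$ for all real $|\zeta|\le2Z$. The two parts of Lemma 4.2(ii) give $t_1t_{-1}=1+O(\varepsilon^c)$ for these $\zeta$. By the two constants theorem, the same holds for complex $|\zeta|\le Z$, with a smaller $c$. With $\Delta=t_0$, we get at bounded heights
$$T(x,\zeta)=\Delta(\zeta)+2\cos(2\pi x+\varphi(\zeta))+O(\varepsilon^c),\tag{4.10}$$
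where $\varphi$ is bounded, and real for real $\zeta$.

Put $\Gamma(w)=\int_0^1\lambda(w+2\cos2\pi x)\,dx$. This is the logarithmic potential of the law $N_0$ of $2\cos2\pi x+2\cos2\pi x'$. Near $0$, the density of $N_0$ is comparable to $\log(1/|w|)$. Also $\Gamma(w)\le C|w|$ for real $w$.

Apply Lemma 4.2(ii) at the height $Y_\zeta=-\operatorname{Im}\varphi/2\pi$, and use (1.4). For some power $\varepsilon_1=\varepsilon^c$,
$$u(\zeta,0)\le\Gamma(\Delta(\zeta))+\varepsilon_1.\tag{4.11}$$

Suppose $\operatorname{dist}(\Delta(\zeta),[-4,4])\ge\varepsilon_1^{1/2}$. Shifting the contour in the definition of $\Gamma$ shows that $u(\zeta,Y)=\Gamma(\Delta)+O(\varepsilon_1)$ for all $|Y-Y_\zeta|\le c\varepsilon_1^{1/2}$. Convexity in $Y$ then gives
$$u(\zeta,0)=\Gamma(\Delta(\zeta))+O(\varepsilon_1^{1/2}).\tag{4.12}$$

*Zeros of $\Delta$.* Since $u(0,0)=0$, (4.12) forces $|\Delta(0)|\le5$. By (2.9) and (4.11), $|\Delta(iZ_1)|\ge10$ for a constant $Z_1$ independent of $Z$.

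Suppose $\Delta$ had no zero in $|\zeta|<Z/2$. Then $\log|\Delta|$ would be harmonic there, even in $\operatorname{Im}\zeta$, and at most $CZ$ with $C$ independent of $Z$. By Harnack's inequality its second derivatives near the origin would be $O(1/Z)$. For large $Z$ this contradicts the values at $0$ and $iZ_1$. We fix such a $Z\ge20Z_0$. By (2.8) we can then choose $C_1$ with $\nu(E_0,Zr)<C_1/(2q)$.

The function $\Delta$ is bounded and oscillates by at least $5$. Hence in $|\zeta|\le3Z/4$ the set where (4.12) may fail has area $O(\varepsilon^c)$, and
$$\|u(\cdot,0)-\Gamma\circ\Delta\|_{L^1}\le C\varepsilon^c.\tag{4.13}$$
The Riesz measure of $u(\cdot,0)$ is the rescaled measure $q\,dN$, which lives on the real line. Thus for every limit of the functions $\Delta$ as $a,n\to\infty$, the preimage of $[-4,4]$ is real. In particular the zeros of such a limit are real and simple.

By compactness, for large $a$ and $n$, the zeros $\zeta_*$ of $\Delta$ in $|\zeta|\le2Z/3$ are real and boundedly many, with $|\Delta'(\zeta_*)|\asymp1$. Moreover, in $|\zeta|\le Z/2$ we have $|\Delta|\asymp\min(1,\operatorname{dist}(\zeta,\{\zeta_*\}))$.

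Test (4.13) against Laplacians of bump functions of width $s$. For $\varepsilon^c\le s\le c$, with a smaller exponent $c$, we obtain
$$q\,\nu(E_0+r\zeta_*,rs)\asymp F(s).\tag{4.14}$$

*Size of the increment.* Let $E\in\mathcal K$, $|\zeta|\le Z/2$, and $d=\min(1,|\Delta(\zeta)|)$. If $d$ exceeds a small power of $\varepsilon$, then by (4.10), $\lambda(T)\ge c\sqrt d$ on an interval of length $c\sqrt d$. So $X_{n+1}(E)\ge cd$ by Lemma 4.2(iii).

In the other direction, Theorem 4(c) at level $n+1$ and (4.11) give
$$\frac c{q_{n+1}}\log\frac{\varepsilon r}{Z_0r_{n+1}(E)}\le J(E,\varepsilon r)\le\frac Cq(d+\varepsilon^c).$$
Hence $X_{n+1}(E)\le C(d+\varepsilon^c)$.

The lower bound on $X_{n+1}$ and (4.14) give the first inequality in (4.2). For the second, choose $E_0$ with $N(E_0)$ at the midpoint of $I$. By the choice of $C_1$, the neighborhood $|\zeta-\zeta_*|\le cs$ of a zero in $|\zeta|<Z/2$ is mapped into $I$. Its image has length at least $cF(s)/q$, and $X_{n+1}\le s$ on it. ∎

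## 5. Random sums and the remaining proofs

**Proof of Theorem 7.** Take independent uniform variables $\upsilon_k$, and set
$$U_k^\pm=\Big[\mathbb P(X_k^\pm<x\mid\mathcal F_{k-1})+\upsilon_k\,\mathbb P(X_k^\pm=x\mid\mathcal F_{k-1})\Big]_{x=X_k^\pm}.$$
Each of the two sequences is i.i.d. uniform. Let $W_k^\pm=F^{-1}(U_k^\pm)$. A constant factor in front of $F$ can be absorbed by rescaling its argument. So (4.2) and $X_k\le C$ give
$$cW_k^--\varepsilon_k\le X_k\le C(W_k^++\varepsilon_k).$$
Almost surely $W_k^\pm\ge k^{-2}$ for large $k$, which absorbs the second term of $\varepsilon_k$. Put $\Phi_n^\pm=\sum_{k\le n}a_kW_k^\pm$, $w_k=a_k^{1-c}$ and $G_n=\sum_{k\le n}w_k$. Then for large $n$,
$$c\Phi_n^--CG_n\le m_n\le C\Phi_n^++CG_n .$$

Fix $\eta>0$ and either sign. The independent events $\mathcal E_k=\{\eta a_kW_k<2w_k\}$ have probability at most $C_\eta a_k^{-c/2}$. Therefore
$$\sum_k\frac{w_k^2\,\mathbb P(\mathcal E_k)}{G_k^2}\le C_\eta\sum_k\frac{w_k}{G_k^{1+c/2}}<\infty.$$
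By Kolmogorov's strong law, $\sum_{k\le n}w_k1_{\mathcal E_k}\le G_n/2+C_\eta n$ for large $n$. Hence $G_n\le\eta\Phi_n+C_\eta n$.

Finally $n\le Cm_n$ by Theorem 4(a), and $n\le5\Phi_n^+$ for large $n$ by the law of large numbers. Taking $\eta$ small completes the proof. ∎

**Proof of Theorem 2(ii).** Suppose the conclusion fails for some $\eta\le\frac12$. By Theorem 6, it suffices to show that $\liminf m_n/\log q_{n+1}>0$ a.e. on each critical block.

Indices with $q_n>q_{n+1}^\eta$ are handled by Theorem 4(a). List the others as $n_j$, and put $b_j=\log q_{n_j+1}$. Then $b_j\ge2b_{j-1}$, and $S_{n_j}>b_j^{1+\eta}$ for large $j$. Use (4.3) with exponent $\eta/4$. Put
$$a^*=\max_{k\le n_j}a_k\ge a_{n_{j-1}+1}\ge\tfrac12e^{b_{j-1}/2}.$$

If $a^*\ge b_j^2$, then $m_{n_j}\ge(a^*)^{1-\eta/4}\ge b_j$ outside an event of probability $C/b_{j-1}$.

Otherwise $\log b_j\ge cb_{j-1}$. Since $n_j\le Cb_j$, the partial quotients $a_k\ge b_j^{\eta/2}$ with $k\le n_j$ sum to at least $S_{n_j}/2$. By Markov's inequality, outside an event of probability $C/\log b_j\le C/b_{j-1}$, those for which $\mathcal B_k$ does not occur sum to at least $S_{n_j}/4$. Then $m_{n_j}\ge(S_{n_j}/4)^{1-\eta/4}\ge b_j$.

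In both cases the exceptional probabilities are summable, so Borel–Cantelli finishes the proof. ∎

**Proof of Theorem 3.** (i) Almost every $\alpha$ has the following properties [IK]:

- $\log q_n\asymp n$;
- $S_n\le Cn\log n$ for infinitely many $n$, by Khintchine's weak law;
- $\sum_{k\le n}\min(a_k,\sqrt n)\ge cn\log n$ for large $n$.

For the last one, the sum has mean comparable to $n\log n$ and, by exponential $\psi$-mixing, variance $O(n^{3/2})$. Apply Chebyshev's inequality along $n=2^i$.

By (4.1) there are $s$ and $a_*$ such that $\mathbb P(X_k^->s\mid\mathcal F_{k-1})\ge\frac12$ for large $k$ with $a_k\ge a_*$. Apply Azuma's inequality with weights $\min(a_k,\sqrt n)$. It gives $m_n\ge cn\log n$ outside a set of measure $e^{-c\log^2n}$, hence for a.e. $E$ and all large $n$.

If $Z_0r_{n+1}\le r<Z_0r_n$, then $\log(1/\nu(E,r))\le Cn$ and $\log(1/r)\ge cn\log n$. So the $\limsup$ is finite. It is positive along $r=Z_0r_n$ with $S_n\le Cn\log n$, by Theorem 4(a) and (c).

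(ii) Suppose $S_n/n\to\infty$ along a subsequence. Since $\log q_n\le n\log(1+S_n/n)$, also $S_n/\log q_n\to\infty$ along it.

Given $\eta>0$, choose $s$ and $a_*$ so that $\mathbb P(X_k^-\le s)\le\eta$ for large $k$ with $a_k\ge a_*$. By Markov's inequality, $m_n\ge\frac s2(S_n-a_*n-C)$ outside a set of measure $2\eta$. Fatou's lemma gives $\limsup m_n/\log q_n=\infty$ outside a set of measure $2\eta$, hence almost everywhere. By Theorem 4(c), the lower local dimension is then zero.

If instead $S_n\le Cn$, Theorem 4 gives $\nu(E,r)\le C/q_n\le Cr^c$ for $Z_0r_{n+1}\le r<Z_0r_n$. ∎

## A. Appendix

### A.1. Slowly varying products

**Lemma A.1.** *Let $a$ be large and $0<\omega\le1/a$. Let $\mathcal A$ be an $SL(2,\mathbb C)$-valued function with $\|\mathcal A\|,\|\mathcal A'\|\le a^{1/100}$. For $k\le2a$, put $x_i=x+i\omega$, $\lambda_i=\lambda(\operatorname{tr}\mathcal A(x_i))$ and $\Pi=\mathcal A(x_{k-1})\cdots\mathcal A(x_0)$.*

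*(i) We have $\log\|\Pi\|\le\sum_{i<k}\lambda_i+a^{0.95}$.*

*(ii) Suppose all $\lambda_i\ge a^{-1/100}$, and let $P_i^\pm$ be the expanding and contracting spectral projections. If $\|P_0^-v\|\le\|P_0^+v\|$ and $\|v\|=1$, then*
$$\log\|\Pi v\|\ge\sum_{i<k}\lambda_i-a^{1/10}.$$
*If also $k\ge a/2$, then $\|P_k^-\Pi v\|\le a^{-1/2}\|P_k^+\Pi v\|$.*

*Proof.* (i) Split the product into pieces of length about $\sqrt a$. In each piece, triangularize the first matrix unitarily and rescale its off-diagonal entry to size at most $a^{-1/10}$. This conjugation has condition number at most $a^{0.11}$. It makes every matrix of the piece have norm at most $e^{\lambda_i}(1+Ca^{-1/10})$. Each change of basis costs at most $\log a$ in the logarithm.

(ii) The eigenvalues are at least $2a^{-1/100}$ apart. So $\|P_i^\pm\|\le Ca^{0.02}$ and $\|P_{i+1}^\pm-P_i^\pm\|\le Ca^{-0.93}$.

Let $t_i$ be the ratio of the contracting to the expanding component after $i$ steps. While $t_i\le1$, we have $t_{i+1}\le e^{-2\lambda_i}t_i+Ca^{-0.93}\le1$. At the same time the expanding component grows by at least $e^{\lambda_i}(1-Ca^{-0.93})$. Both claims follow. ∎

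### A.2. The series criterion

**Lemma A.2.** *Let $W_k$ be i.i.d. with distribution $F$, and $\Phi_n=\sum_{k\le n}a_kW_k$. Then $\liminf\Phi_n/\log q_{n+1}$ is almost surely zero if (1.2) holds, and almost surely positive otherwise.*

*Proof.* Put $b_n=\log q_{n+1}$, so that $v_n(\eta)=\mathbb P(\Phi_n\le\eta b_n)$. The second claim is the Borel–Cantelli lemma.

Assume (1.2). Since $\mathbb EW^{-1/2}=4$, we have $\mathbb Ee^{-tW}\le Ct^{-1/2}$. For a large fixed $t$, therefore,
$$\mathbb Ee^{-t\Phi_n}\le\prod_{k\le n}(a_k+1)^{-1/2}\le q_n^{-1/2}.$$
Let $\eta\le1/(8t)$. Indices with $q_{n+1}<q_n^2$ have $v_n(\eta)\le q_n^{-1/4}$, and may be discarded.

Along the remaining indices, $b_n$ at least doubles at each step. By Jensen's inequality $\mathbb E\Phi_n^{-1/2}\le4S_n^{-1/2}$, so $v_n(\eta)\le4(b_n/S_n)^{1/2}$. Thus the indices with $S_n>b_n^2$ may also be discarded. The series still diverges.

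For consecutive surviving indices $n<n'$, we have $b_{n'}^2\ge a_{n+1}\ge\frac12e^{b_n/2}$. Hence $\Phi_n\le b_n^2=o(b_{n'})$. The events $\{\Phi_{n'}-\Phi_n\le\eta b_{n'}\}$ are independent and have probability at least $v_{n'}(\eta)$. So infinitely many of them occur, and the $\liminf$ is at most $\eta$. ∎
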